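# Beyond Thue–Morse: the maximal order of vanishing of ±1 polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine asymptotically, for every $N$, the largest multiplicity of the zero at $1$ of a polynomial of degree $N-1$ with coefficients $\pm1$. In particular, the least $N$ admitting multiplicity $m$ is
$$\exp\Big((1+o(1))\sqrt{\tfrac12 m\log m}\Big).$$
This settles the growth rate in a problem of Byrnes and Boyd, for which the known upper bounds were exponential in $m$. The same formula holds in Prouhet's problem of splitting $\{0,\dots,N-1\}$ into any fixed number of classes with equal power sums.

## 1. Introduction

Fix $r\ge2$ and let $I=\{0,\dots,N-1\}$. A partition $(S_1,\dots,S_r)$ of $I$ has *order $m$* if $\sum_{n\in S_i}F(n)$ is independent of $i$ for every polynomial $F$ of degree less than $m$. Let $m_r(N)$ be the largest order of such a partition, and let $N_r(m)$ be the least $N$ with $m_r(N)\ge m$.

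Thus $m_2(N)$ is the largest multiplicity of the zero at $1$ of a *Littlewood polynomial* $\sum_{n<N}\pm x^n$. It is also the largest order of a spectral-null code of length $N$.

### Previous results

Prouhet [11] proved in 1851 that $N_r(m)\le r^m$. For $r=2$ his example is the Thue–Morse polynomial $\prod_{j<m}(1-x^{2^j})$, and Byrnes asked whether it is optimal. See [5] for background.

Boyd [6, 7] showed that it is optimal for $m\le5$, but that $N_2(6)=48$ and $N_2(7)=96$. He also proved that $N_2(m)\ge e^{(1+o(1))\sqrt m}$. His argument gives $m_2(N)\ll(\log N)^2/\log\log N$.

Berend and Golan [3] found $N_2(8)=144$, and Buhler, Golan, Pratt and Wagon [8] found $N_2(9)=192$. Since $m_2(NN')\ge m_2(N)+m_2(N')$, this gives
$$N_2(m)\ll192^{m/9}=(1.793\ldots)^m.$$
To my knowledge this was the best upper bound. In particular, it was not known whether $m_2(N)/\log N$ is bounded.

For the Thue–Morse lengths themselves, Stong (see [8]) showed that $m_2(2^{51})\ge52$. Hence $m_2(2^k)\ge\lfloor 52k/51\rfloor$.

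Finally, let $Q_m$ be the least power of $2$ exceeding $m$. The condition $Q_m\mid N$ is necessary for $m_2(N)\ge m$. Freiman and Litsyn [9] proved that it is sufficient once $N$ exceeds an unspecified threshold depending on $m$.

### New results

Define
$$b_r(N)=\max\Big\{b\ge0:\ r\mid\tbinom Nj\text{ for }1\le j\le b\Big\},\qquad c(N)=\min_{p^a\nmid N}\frac{\varphi(p^a)}{\log p},$$
where the minimum is over prime powers. For example, $b_2(N)=2^v-1$ when $2^v\,\|\,N$. Put
$$M_r(N)=\min\{b_r(N),\ c(N)\log N\}.$$

**Theorem 1.** *For every $r\ge2$ there is a constant $C_r$ such that, for all $N\ge3$,*
$$\Big(1-C_r\frac{\log\log N}{\log N}\Big)M_r(N)\le m_r(N)\le M_r(N).$$

The upper bound is essentially Boyd's. The lower bound is the main result. For $r=2$ its relative error term has the best possible order (§6.4).

**Corollary 2.** *For every fixed $r\ge2$,*
$$\max_{N\le X}m_r(N)\sim\frac{(\log X)^2}{\log\log X},\qquad \log N_r(m)\sim\sqrt{\tfrac12m\log m}.$$
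*Moreover, for $k\ge2$,*
$$m_2(2^k)=\frac{\log4}{\log3}\,k+O(\log k).$$

So even at its own lengths, the Thue–Morse polynomial falls short of optimal by the factor $1.2618\ldots$ in the limit. We also locate the Freiman–Litsyn threshold up to a polynomial factor.

**Theorem 3.** *For large $m$, let $N^\dagger(m)$ be the largest multiple $N$ of $Q_m$ with $m_2(N)<m$. Then $\log N^\dagger(m)=\kappa m+O(\log m)$, where $\kappa=\log 2$ if $m+1$ is a power of $2$, and $\kappa=\frac12\log3$ otherwise.*

### Method

One step of the proof resembles a mechanism of Bettin, Molteni and Sanna [4]. They treat a Thue–Morse block as a high-order difference operator with coefficients $\pm1$. They use this to show that an unusually good approximation forces an exact sign pattern.

We prove a similar principle for the frequencies in a Fourier integral. The Thue–Morse block is too long for our range, so we use a short block with the same cancellation, together with its dilates. These show that if a polynomial is unusually close to the integers on $I$, then the nearest integers satisfy an exact cyclotomic recurrence (§3). A resultant inequality controls which cyclotomic factors can occur (§4). We then colour $I$ at random, with small biases chosen so that every major arc contributes positively (§5).

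The combination of Fourier inversion and local correction follows Kuperberg, Lovett and Peled [10]. The biases come from Banaszczyk's transference method [2]. The proof does not give explicit partitions.

### Notation

We write $L=\log N$, $\lambda=\log L$, $\mathrm e(t)=e^{2\pi it}$ and
$$U_N(x)=1+x+\dots+x^{N-1}.$$
The distance from $t$ to $\mathbb Z$ is $\|t\|_{\mathbb T}$. For a sequence $g$ on $\mathbb Z$, put $(Tg)(n)=g(n+1)$ and $\|g\|_1=\sum_{n\in I}|g(n)|$. As usual, $\Phi_d$ is the $d$th cyclotomic polynomial and $\Lambda$ is the von Mangoldt function. Implied constants, and the meaning of "$N$ large", depend at most on $r$.

## 2. The upper bound

Let $(S_1,\dots,S_r)$ have order $m$. For $1\le j\le m$,
$$\binom Nj=\sum_{n\in I}\binom n{j-1}=r\sum_{n\in S_1}\binom n{j-1}.$$
Hence $m\le b_r(N)$.

Let $q=p^a\nmid N$ and let $\zeta$ be a primitive $q$th root of unity. If $\xi\in\mathbb Q(\zeta)$ is a root of unity of order $p^j>1$, then $\xi-1$ has norm $\pm p^{\varphi(q)/\varphi(p^j)}$. So the norm of $U_N(\zeta)=(\zeta^N-1)/(\zeta-1)$ divides $p^{\varphi(q)-1}$. In particular, $U_N(\zeta)\notin r\mathbb Z[\zeta]$.

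The polynomials $P_i=\sum_{n\in S_i}x^n$ add up to $U_N$. Therefore some difference $P=P_i-P_j$ does not vanish at $\zeta$. Since $(x-1)^m\mid P$, and all conjugates of $P(\zeta)$ have modulus at most $N$, taking norms gives $p^m\le N^{\varphi(q)}$. This proves $m_r(N)\le M_r(N)$.

By the prime number theorem, the least prime not dividing $N$ is at most $(1+o(1))L$. Since $(t-1)/\log t$ is increasing,
$$1<c(N)\le(1+o(1))L/\lambda. \tag{1}$$

## 3. Short blocks and rigidity

*Throughout §§3–5, $N$ is large and $1\le m\le L^2$. All estimates are uniform in $m$.* Let $V$ be the space of real polynomials of degree less than $m$, viewed as sequences on $\mathbb Z$.

The short block comes from the classical pigeonhole argument.

**Lemma 4.** *There is a polynomial $A(x)=\sum_{j=0}^Da_jx^j$ divisible by $(x-1)^m$, with $a_j\in\{0,\pm1\}$, $a_0a_D\ne0$ and $D\le L^5$.*

*Proof.* Let $n=\lfloor L^5\rfloor$. As $S$ ranges over subsets of $\{0,\dots,n-1\}$, the vector $(\sum_{s\in S}s^j)_{0\le j<m}$ takes at most
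$$(n^m+1)^m=\exp(O(L^4\lambda))<2^n$$
values. Subtract the generating polynomials of two distinct subsets with the same vector, and divide by a power of $x$. ∎

Fix such an $A$. Let $B$ be the monic greatest common divisor in $\mathbb Q[x]$ of
$$A(x),\ A(x^2),\ \dots,\ A(x^{D+1}).$$
Then $(x-1)^m\mid B$ and $\deg B\le D$. If $B(z)=0$, then $z\neq0$ and $z,z^2,\dots,z^{D+1}$ are all roots of $A$, so two of them coincide. Thus $B$ is a product of polynomials $\Phi_d$ with $d\le D$, possibly with repetitions.

Put
$$W=\{g:\mathbb Z\to\mathbb R:\ B(T)g=0\},$$
and let $W_{\mathbb Z}$ be the group of integer sequences in $W$. Then $V\subseteq W$, $\dim W\le D$, and $\|\cdot\|_1$ is a norm on $W$. Since $B\in\mathbb Z[x]$ is monic with $B(0)=\pm1$, the group $W_{\mathbb Z}$ is a full lattice in $W$.

**Lemma 5 (rigidity).** *If $F\in V$ and $\sum_{n\in I}\|F(n)\|_{\mathbb T}^2\le N^{1/10}$, then there is $h\in W_{\mathbb Z}$ with $|F(n)-h(n)|\le N^{-2/5}$ for all $n\in I$.*

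*Proof.* Let $K=\lfloor N/(3D)\rfloor$ and $n\in I$. Choose $\sigma=\pm1$ so that $n+\sigma jk\in I$ whenever $0\le j\le D$ and $1\le k\le K$. Since $\sum_ja_jF(n+\sigma jk)=0$ and $a_0=\pm1$,
$$\|F(n)\|_{\mathbb T}\le\sum_{j=1}^D\|F(n+\sigma jk)\|_{\mathbb T}.$$
Average over $k$, and apply Cauchy–Schwarz for each $j$. This gives
$$\|F(n)\|_{\mathbb T}\le D\,(N^{1/10}/K)^{1/2}\le N^{-2/5}.$$

For $n\in I$, let $h(n)$ be the integer nearest to $F(n)$. If $1\le k\le D+1$ and $0\le n<N-kD$, then
$$(A(T^k)h)(n)=(A(T^k)(h-F))(n)$$
is an integer of modulus at most $(D+1)N^{-2/5}<1$. So it is zero.

By the case $k=1$, and because $a_0,a_D=\pm1$, we can extend $h$ to an integer sequence on $\mathbb Z$ with $A(T)h=0$. For $k\le D+1$, the sequence $A(T^k)h$ is also annihilated by $A(T)$. It vanishes at $D$ consecutive integers, so it vanishes identically. Bézout's identity now gives $B(T)h=0$. ∎

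Every $g\in W$ has a unique expansion
$$g(n)=\sum_{\zeta}P_\zeta(n)\zeta^n \tag{2}$$
over the distinct roots of $B$, with complex polynomials $P_\zeta$ of degree less than $D$. The terms are nearly orthogonal on $I$, which gives the next estimate.

**Lemma 6.** *For $g$ as in (2), every $\zeta$ and every $k\ge0$,*
$$\max_{[0,N]}|P_\zeta^{(k)}|\le(64D^2/N)^{k+1}\|g\|_1.$$

*Proof.* Markov's inequality states that, for $\deg P\le D$,
$$\max_{[0,N]}|P'|\le(2D^2/N)\max_{[0,N]}|P|.$$
So it suffices to treat $k=0$.

Choose $\zeta$ for which $Y=\max_{[0,N]}|P_\zeta|$ is largest. By Markov's inequality, $|P_\zeta|\ge Y/2$ on a subinterval of $[0,N]$ of length $N/(4D^2)$. This interval contains at least $N/(8D^2)$ points of $I$, so
$$\sum_{n\in I}|P_\zeta(n)|^2\ge\frac{NY^2}{32D^2}.$$

For another root $\xi$ of $B$, the number $\xi\bar\zeta\ne1$ is a root of unity of order at most $D^2$. The partial sums of its powers are therefore bounded by $D^2$. On $[0,N]$, the function $P_\xi\overline{P_\zeta}$ is bounded by $Y^2$ and has total variation at most $4D^2Y^2$. Partial summation gives
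$$\Big|\sum_{n\in I}P_\xi(n)\overline{P_\zeta(n)}(\xi\bar\zeta)^n\Big|\le5D^4Y^2.$$
Consequently
$$Y\|g\|_1\ge\Big|\sum_{n\in I}g(n)\overline{P_\zeta(n)\zeta^n}\Big|\ge Y^2\Big(\frac N{32D^2}-5D^5\Big)\ge\frac{NY^2}{64D^2}.\qquad∎$$

## 4. Nearly polynomial integer sequences

Call $h\in W_{\mathbb Z}$ *nearly polynomial* if $\|h-F\|_1\le L^{10}$ for some $F\in V$.

The *minimal polynomial* of $h$ is the monic $G\in\mathbb Q[x]$ of least degree with $G(T)h=0$. It divides $B$. It is also minimal over $\mathbb C$, because linear dependence among rational sequences is unchanged by extending the field.

**Proposition 7.** *There is an absolute constant $C_0>0$ with the following property. Let $h\neq 0$ be nearly polynomial, with minimal polynomial $G=\prod_{d\le D}\Phi_d^{\nu_d}$. Then $\nu_1\le m$, and for every $d$ and every prime $p\mid d$,*
$$\nu_d\,\varphi(d)\le\Big(1+C_0\frac\lambda L\Big)\frac{m\log p}{L}. \tag{3}$$

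*Proof.* Put $w_d=\nu_d\varphi(d)$, with $\nu_d=0$ for $d>D$. Expand $h$ as in (2). If $\zeta$ has order $d$ and $\nu_d\geq 1$, then $P_\zeta$ has degree exactly $\nu_d-1$. Call $d$ *active* if either $d>1$ and $\nu_d\ge1$, or $d=1$ and $\nu_1>m$.

*Step 1: a norm inequality.* Let $d$ be active, let $\zeta$ have order $d$, and write $\nu=\nu_d$. The derivative $\beta_\zeta=P_\zeta^{(\nu-1)}$ is a nonzero constant. As $d$ is active, this constant is unchanged when $h$ is replaced by $h-F$ with $F\in V$. Lemma 6 therefore gives
$$0<|\beta_\zeta|\le(64L^{20}/N)^{\nu}.$$

Let $R_\zeta(x)=G(x)/(x-\zeta)\in\mathbb Z[\zeta][x]$, and put $\alpha_\zeta=(R_\zeta(T)h)(0)$. As $\zeta$ runs over the roots of order $d$, the $\alpha_\zeta$ are algebraic integers permuted by the Galois group.

The operator $R_\zeta(T)$ annihilates every term of (2) except the one belonging to $\zeta$. Also, $(T-\zeta)^{\nu-1}$ sends $P_\zeta(n)\zeta^n$ to $\beta_\zeta\zeta^{n+\nu-1}$. Hence
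$$\alpha_\zeta=\zeta^{\nu-1}\beta_\zeta\,\Phi_d'(\zeta)^\nu\prod_{d'\ne d}\Phi_{d'}(\zeta)^{\nu_{d'}}\ne0.$$
The number $\Phi_d'(\zeta)$ divides $d$ in $\mathbb Z[\zeta]$, so its norm has modulus at most $d^{\varphi(d)}$. Multiplying over the roots of order $d$, and using $d\le L^5$, we obtain
$$1\le\prod_\zeta|\alpha_\zeta|\le(64L^{25}/N)^{w_d}\prod_{d'\ne d}|\operatorname{Res}(\Phi_d,\Phi_{d'})|^{\nu_{d'}}.$$

We use the classical formula for these resultants [1]. For $s>t\ge1$, the number $|\operatorname{Res}(\Phi_s,\Phi_t)|$ equals $p^{\varphi(t)}$ if $s/t$ is a power of a prime $p$, and equals $1$ otherwise. Take logarithms and use $\varphi(dq)\ge\varphi(d)\varphi(q)$. For every active $d$ this gives
$$(L-26\lambda)\,w_d\le\sum_{q\mid d}\Lambda(q)\,w_{d/q}+\sum_{q\le D}\frac{\Lambda(q)}{\varphi(q)}\,w_{dq}. \tag{4}$$
By Mertens' estimate, the coefficients on the right have sum
$$\log d+\sum_{q\le D}\frac{\Lambda(q)}{\varphi(q)}=O(\lambda). \tag{5}$$

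*Step 2: a maximum principle.* Since $h\ne0$, the maximum of the $w_d$ is positive. By (4) and (5), it cannot be attained at an active index. So it is attained at $d=1$, and $1$ is not active. Thus
$$w_d\le w_1=\nu_1\le m\quad\text{for all }d. \tag{6}$$

*Step 3: iteration.* Inequality (4) holds for all $1<d\le D$, since it is trivial when $w_d=0$. Write $d'\sim d$ if $d'>1$ and one of $d'/d$, $d/d'$ is a prime power. Separating the term $q=d$ in the first sum of (4) gives
$$(L-26\lambda)\,w_d\le m\Lambda(d)+O\big(\lambda\max_{d'\sim d}w_{d'}\big)\qquad(1<d\le D). \tag{7}$$
Inserting (6) into (7) gives $w_d\ll m\lambda/L$ for all $d>1$. Inserting this bound into (7) gives
$$w_d\ll\frac{m\Lambda(d)}L+\frac{m\lambda^2}{L^2}\qquad(d>1). \tag{8}$$
This proves (3) when $d$ is not a prime power.

If $d$ is a power of $p$, then every $d'\sim d$ is a multiple of $p$, so $\Lambda(d')\le\log p$. By (8), $w_{d'}\ll m(\log p)/L$. One more application of (7) gives (3). ∎

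## 5. An existence criterion

We now show that nearly polynomial sequences are the only possible source of obstructions.

**Proposition 8.** *Suppose that $r$ divides $\sum_{n\in I}h(n)$ for every nearly polynomial $h$. Then $m_r(N)\ge m$.*

We need a transference lemma. Its proof is Banaszczyk's Gaussian argument [2].

**Lemma 9.** *Let $\Gamma$ be a full lattice in a real normed space of dimension $k\ge1$, and let $R>0$. Let $\chi:\Gamma\to\mathbb R/\mathbb Z$ be a homomorphism that vanishes on every lattice vector of norm at most $R$. Then there is a linear functional $f$ of norm at most $k^{3/2}/R$ with $f\equiv\chi\pmod 1$ on $\Gamma$.*

*Proof.* By John's theorem, there is a Euclidean norm with $|x|\le\|x\|\le\sqrt k\,|x|$. Write $\rho_s(S)=\sum_{x\in S}e^{-\pi|x|^2/s^2}$. For any full lattice $\Omega$, with dual $\Omega^*$, Poisson summation gives
$$\rho_s(\Omega+u)=\frac{s^k}{\det\Omega}\sum_{y\in\Omega^*}e^{-\pi s^2|y|^2}\cos(2\pi\langle y,u\rangle). \tag{9}$$
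Hence $\rho_{2s}(\Omega+u)\le2^k\rho_s(\Omega)$. It follows that
$$\rho_s\big(\{x\in\Omega+u:|x|>s\sqrt k\}\big)\le e^{-3\pi k/4}\rho_{2s}(\Omega+u)\le\tfrac15\rho_s(\Omega). \tag{10}$$

Choose $u$ with $\chi(\gamma)\equiv\langle u,\gamma\rangle$ on $\Gamma$, and take $s=R/k$. Then $\chi(\gamma)=0$ whenever $|\gamma|\le s\sqrt k$. By (10) for the unshifted lattice $\Gamma$,
$$\sum_{\gamma\in\Gamma}e^{-\pi|\gamma|^2/s^2}\cos(2\pi\langle u,\gamma\rangle)\ge\tfrac35\rho_s(\Gamma).$$
By (9), this says that $\rho_{1/s}(\Gamma^*+u)\ge\frac35\rho_{1/s}(\Gamma^*)$. Now (10), applied to $\Gamma^*$ with parameter $1/s$, shows that some $y\in\Gamma^*+u$ has $|y|\le\sqrt k/s$. Take $f=\langle y,\cdot\rangle$. ∎

*Proof of Proposition 8.*

*Step 1: the biases.* Give $W/V$ the quotient norm induced by $\|\cdot\|_1$. The space $V$ is spanned by elements of $W_{\mathbb Z}$, so the image $\Gamma$ of $W_{\mathbb Z}$ in $W/V$ is a full lattice. By hypothesis, the homomorphism
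$$\chi(h)=-\frac1r\sum_{n\in I}h(n)\pmod 1$$
is well defined on $\Gamma$ and vanishes on its vectors of norm at most $L^{10}$.

Lemma 9 lifts $\chi$ to a functional of norm at most $D^{3/2}L^{-10}\le L^{-2}$. (If $W=V$, take the zero functional.) Pull it back to $W$, and extend it to $\ell^1(I)$ by the Hahn–Banach theorem. The extension has the form $g\mapsto\sum_{n\in I}\mu_ng(n)$ with $|\mu_n|\le L^{-2}$. The numbers $p_n=1/r+\mu_n$ then satisfy
$$\sum_{n\in I}p_nF(n)=\frac1r\sum_{n\in I}F(n)\qquad(F\in V), \tag{11}$$
$$\sum_{n\in I}p_nh(n)\in\mathbb Z\qquad(h\in W_{\mathbb Z}). \tag{12}$$

*Step 2: the random partition.* Colour the points of $I$ independently. The point $n$ receives each of the colours $1,\dots,r-1$ with probability $p_n$, and colour $r$ with the remaining probability. All these probabilities are at least $1/(2r)$. Let $X_{n,i}$ be the indicator that $n$ has colour $i$, and put
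$$Z_{ij}=\sum_{n\in I}(X_{n,i}-p_n)\binom nj\qquad(1\le i<r,\ 0\le j<m).$$
By (12), $Z$ is an integer vector. By (11), the colouring has order $m$ if $Z=0$. Fourier inversion gives
$$\mathbb P(Z=0)=\int_{[-1/2,1/2]^{(r-1)m}}\operatorname{Re}\psi(\theta)\,d\theta,\qquad\psi(\theta)=\mathbb E\,\mathrm e(\theta\cdot Z).$$
For each $\theta$, write
$$F_i(n)=\sum_{j<m}\theta_{ij}\binom nj,\qquad S(\theta)=\sum_{i<r}\sum_{n\in I}\|F_i(n)\|_{\mathbb T}^2.$$

*Step 3: minor arcs.* By independence, $|\psi(\theta)|=\prod_n|\psi_n|$, where $\psi_n=\mathbb E\,\mathrm e\big(\sum_{i<r}X_{n,i}F_i(n)\big)$. Expand $1-|\psi_n|^2$ as a sum of nonnegative terms over pairs of colours, and keep the pairs that involve colour $r$. This gives
$$1-|\psi_n|^2\ge\frac{2}{4r^2}\sum_{i<r}\big(1-\cos2\pi F_i(n)\big)\ge\frac4{r^2}\sum_{i<r}\|F_i(n)\|_{\mathbb T}^2.$$
So $|\psi(\theta)|\le\exp(-2N^{1/10}/r^2)$ whenever $S(\theta)>N^{1/10}$.

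*Step 4: every major arc is positive.* Suppose that $S(\theta)\le N^{1/10}$. By Lemma 5, $F_i=h_i+g_i$ with $h_i\in W_{\mathbb Z}$ and $|g_i|\le N^{-2/5}$ on $I$. By (12), the sum $\sum_n(X_{n,i}-p_n)h_i(n)$ is always an integer. Hence
$$\psi(\theta)=\prod_{n\in I}\mathbb E\,\mathrm e(Y_n),\qquad Y_n=\sum_{i<r}(X_{n,i}-p_n)g_i(n).$$
Each $Y_n$ has mean zero and modulus at most $rN^{-2/5}$. By Taylor expansion,
$$\mathbb E\,\mathrm e(Y_n)=\exp\big(-2\pi^2\,\mathbb EY_n^2+O(N^{-6/5})\big).$$
Thus $\psi(\theta)$ is nonzero with argument $O(N^{-1/5})$, and so $\operatorname{Re}\psi(\theta)>0$.

*Step 5: conclusion.* We always have $|Z_{ij}|\le N^m$. On the box where all $|\theta_{ij}|\le N^{-m-1}$, it follows that $|\theta\cdot Z|\le rm/N$, so $\operatorname{Re}\psi\ge\frac12$ there. Everywhere else, Steps 3 and 4 give $\operatorname{Re}\psi\ge-\exp(-2N^{1/10}/r^2)$. Therefore
$$\mathbb P(Z=0)\ge\tfrac12N^{-rm(m+1)}-\exp(-2N^{1/10}/r^2).$$
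The first term is at least $\exp(-O(L^5))$, so the probability is positive. ∎

We shall verify the hypothesis of Proposition 8 as follows. If $h\in W_{\mathbb Z}$ has minimal polynomial $G$, then $G(T)h=0$ and $\sum_{n\in I}h(n)=(U_N(T)h)(0)$. So, for any positive integer $s$,
$$U_N\in(s,G)\quad\Longrightarrow\quad s\ \Big|\ \sum_{n\in I}h(n), \tag{13}$$
where $(s,G)$ denotes the ideal of $\mathbb Z[x]$ generated by $s$ and $G$.

## 6. Proofs of the main results

### 6.1. The lower bound in Theorem 1

By enlarging $C_r$, we may assume that $N$ is large. We may also assume that $b=b_r(N)\ge1$. Put
$$C=\max\{C_0+1,\ 20\log_2r\},\qquad m=\big\lceil(1-C\lambda/L)M_r(N)\big\rceil.$$
Then $1\le m\le b$. By (1), we have $m\le L^2$ and
$$m\le(1-C_0\lambda/L)\,c(N)L. \tag{14}$$

Let $h\ne0$ be nearly polynomial, with minimal polynomial $G=\prod\Phi_d^{\nu_d}$. By Proposition 8 and (13), it suffices to prove that $U_N\in(\ell^a,G)$ for each prime power $\ell^a\,\|\,r$.

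*Only divisors of $N$ occur in $G$.* If $d\nmid N$, then some power $q$ of a prime $p$ divides $d$ but not $N$. By (3) and (14),
$$\nu_d\varphi(d)<c(N)\log p\le\varphi(q)\le\varphi(d).$$
So $\nu_d=0$.

*Reduction modulo $\ell^a$.* Write $N=\ell^vN'$ with $\ell\nmid N'$. Put $y=x^{N'}$ and $G^*=\prod_{d>1}\Phi_d^{\nu_d}$. Every divisor of $N$ has the form $d_0\ell^j$ with $d_0\mid N'$, and
$$\Phi_{d_0\ell^j}\equiv\Phi_{d_0}^{\varphi(\ell^j)}\pmod\ell.$$
Hence $G^*\equiv\prod_{d_0\mid N'}\Phi_{d_0}^{t(d_0)}\pmod \ell$, where
$$t(d_0)=\sum_{j\ge0,\ d_0\ell^j>1}\nu_{d_0\ell^j}\,\varphi(\ell^j).$$
By (3), the term $j=0$, if present, is at most $2m(\log D)/L$. There are at most $\log D/\log\ell$ nonzero terms with $j\ge1$. By (3) with $p=\ell$, each is at most $2m(\log\ell)/L$. So $t=\max_{d_0}t(d_0)$ satisfies
$$t\le4m(\log D)/L\le20\,b\lambda/L.$$

Since $y-1=\prod_{d_0\mid N'}\Phi_{d_0}$, we have $(y-1)^t\in(\ell,G^*)$. Hence $(y-1)^{at}\in(\ell^a,G^*)$. As $\nu_1\le m$, it follows that $(y-1)^{m+at}\in(\ell^a,G)$. Moreover,
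$$m+at<(1-C\lambda/L)b+1+20ab\lambda/L\le b+1.$$
Since $m+at$ and $b$ are integers, $m+at\le b$. Thus
$$(y-1)^b\in(\ell^a,G). \tag{15}$$

*The binomial condition.* By the definition of $b$, the polynomial
$$U_N(z)=\sum_{j\ge1}\binom Nj(z-1)^{j-1}$$
is zero in the ring $\mathbb Z[z]/(\ell^a,(z-1)^b)$. We have $U_N(z)=U_{\ell^v}(z)\,U_{N'}(z^{\ell^v})$. The second factor is a unit in this ring, because it is congruent to $N'$ modulo the nilpotent element $z-1$. So $U_{\ell^v}(z)\in(\ell^a,(z-1)^b)$.

Substituting $z=y$ and using (15), we conclude that
$$U_N(x)=U_{N'}(x)\,U_{\ell^v}(y)\in(\ell^a,G).\qquad∎$$

### 6.2. Proof of Corollary 2

The upper bound for $\max_{N\le X}m_r(N)$ follows from Theorem 1 and (1).

For the lower bound, fix $0<\varepsilon<1$ and put
$$y=\lfloor(1-\varepsilon)\log X\rfloor,\qquad k=\lceil\sqrt y\,\rceil,\qquad N=r^k\operatorname{lcm}(1,\dots,y).$$
Then $\log N\sim y$, so $N\le X$ for large $X$. The identity $j\binom Nj=N\binom{N-1}{j-1}$ shows that $b_r(N)\ge2^{k-1}$. Every prime power $q=p^a$ satisfies $\varphi(q)/\log p\ge(q-1)/\log q$, so $c(N)\ge(y-1)/\log y$. Theorem 1 now gives
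$$m_r(N)\ge(1-o(1))\,y^2/\log y.$$
Letting $\varepsilon\to0$ proves the first formula.

We have $N_r(m)\le X$ exactly when $\max_{N\le X}m_r(N)\ge m$. So the second formula follows by inverting the first.

Finally, $b_2(2^k)=2^k-1$ and $c(2^k)=2/\log3$. Theorem 1 then gives the third formula. ∎

### 6.3. Proof of Theorem 3

*Upper bound.* Let $m$ be large, $Q_m\mid N$, and $L\ge\kappa m+(C_0+1)\log m$. Then $N$ is large and $m\le L^2$. Since $t-C_0\log t$ is increasing for large $t$,
$$\frac{L}{1+C_0\lambda/L}\ge L-C_0\lambda>\kappa m.$$
Let $h\ne0$ be nearly polynomial, with minimal polynomial $G=\prod\Phi_d^{\nu_d}$. Proposition 7 gives $\nu_1\le m$ and
$$\nu_d\varphi(d)<(\log p)/\kappa\qquad(p\mid d).$$

Suppose first that $m+1=Q_m$. Then $(\log p)/\kappa\le p-1\le\varphi(d)$ for every prime $p\mid d$. Hence $G\mid(x-1)^m$.

Otherwise $m+2\le Q_m$. Now $(\log p)/\kappa\le p-1$ for odd $p$, and $(\log2)/\kappa<2$. Hence $G\mid(x-1)^m(x+1)$.

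In both cases, modulo $2$, the polynomial $G$ divides $(x-1)^{Q_m-1}\equiv U_{Q_m}$, which divides $U_N$. By (13) and Proposition 8, $m_2(N)\ge m$.

*Lower bound.* This uses known obstructions [3, 6, 7]. Let $N=Q_mu$, where $u$ is the largest integer coprime to $6$ with $Q_mu<e^{\kappa m}$. Then $\log N=\kappa m+o(1)$, and it suffices to show that $m_2(N)<m$.

If $\kappa=\frac12\log3$, then §2 with $q=3$ gives $m_2(N)\le2L/\log3<m$.

If $m+1=Q_m$, suppose that a Littlewood polynomial $P$ of length $N$ is divisible by $(x-1)^m$. Then $2^m\mid P(-1)$ and $|P(-1)|\le N<2^m$, so $P(-1)=0$. Hence $(x-1)^{m+1}$ divides $P$ modulo $2$. But $P\equiv U_N\pmod 2$, and the zero of $U_N$ at $1$ has multiplicity exactly $Q_m-1=m$ modulo $2$. This is a contradiction. ∎

### 6.4. The error term in Theorem 1 is sharp for $r=2$

Let $y$ be a large integer and choose $v$ with $y^{3/2}\le2^v<2y^{3/2}$. Let $N$ be $2^v$ times the odd part of $\operatorname{lcm}(1,\dots,y)$. Then $L\sim y$ and $c(N)\ge(y-1)/\log y$. Hence $M_2(N)=b$, where $b=2^v-1$. By Theorem 1, $m=m_2(N)$ satisfies $m\sim b\asymp L^{3/2}$.

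Let $P$ be a Littlewood polynomial of length $N$ divisible by $(x-1)^m$, and let $k_j$ be the multiplicity of $\Phi_{2^j}$ in $P$. Reduction modulo $2$ gives
$$m+\sum_{j\ge1}2^{j-1}k_j\le b. \tag{16}$$

Let $\zeta$ have order $2^j$. If $k_j\le m/2$, then $P^{(k_j)}(\zeta)$ is a nonzero multiple of $(1-\zeta)^{m-k_j}$ in $\mathbb Z[\zeta]$, and its conjugates have modulus at most $N^{k_j+1}$. Taking norms gives
$$2^{j-1}(k_j+1)L\ge\tfrac12m\log2.$$
This inequality is trivial if $k_j>m/2$. Hence $2^{j-1}k_j\gg m/L$ whenever $2\le2^j\le L^{1/3}$. There are $\gg\lambda$ such indices, so (16) yields
$$M_2(N)-m_2(N)\gg\frac{\log\log N}{\log N}\,M_2(N).$$
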